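\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,textwidth=425pt,textheight=650pt,tmargin=3cm,marginratio=1:1]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\SL}{SL}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\af}{\mathfrak{a}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Kc}{\mathcal{K}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
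\newcommand{\negl}{O(T^{-\infty})}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{On the Sobolev gap of unitary representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Sobolev gap, i.e.\ the loss of derivatives in the Casselman--Wallach theorem, on the entire unitary dual of a connected semisimple Lie group with finite center, and for all symmetric weights. For isometric norms it equals $\rho(\hh)$, where $\hh$ is the neutral element of the nilpotent orbit attached to the representation. We also find the exact Sobolev order of the sup-norm on cusp forms for $\SL(n,\R)$, without any Ramanujan hypothesis. Both results rest on an estimate for matrix coefficients which has tempered strength, but holds in every unitary representation.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected semisimple Lie group with finite center and $K$ a maximal compact subgroup. Let $(\pi,\Hc)$ be an irreducible unitary representation, $q=\|\cdot\|$ its norm and $V$ its Harish-Chandra module. A norm $p$ on $V$ is \emph{$G$-continuous} if its completion is a Banach representation of $G$ with Harish-Chandra module $V$. By a \emph{weight} we mean a positive, locally bounded, submultiplicative function $w$ on $G$ with $w(g)=w(g^{-1})$. We write $\Norm(V,w)$ for the set of $G$-continuous norms for which $g$ has operator norm $O(w(g))$. With $\Delta_K\geq0$ the Laplace element of $K$, the Sobolev norms of $p$ are
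$$p_s(v):=p\big((1+\Delta_K)^{s/2}v\big)\qquad(v\in V,\ s\in\R)\,.$$

Gimperlein and Kr\"otz \cite{gk} compared different Sobolev scales built from one Banach norm, and bounded the shift of the index between them. The Casselman--Wallach theorem \cite{c,w,bk} says that scales built from different $G$-continuous norms also agree up to a shift. Bernstein, Ganguly, Kr\"otz, Kuit and Sayag \cite{bgkks} measure this shift by the \emph{Sobolev gap}
$$\gap(V,w):=\inf\{s\geq0\mid p'\lesssim p_s\text{ for all }p,p'\in\Norm(V,w)\}\,.$$
They computed $\gap(V):=\gap(V,\one)$ for the minimal principal series with imaginary parameter and for the unitary dual of $\SL(2,\R)$, and showed that $\gap(V)\geq\operatorname{GKdim}V$. They conjectured that the gap is bounded on the unitary dual, and left its value open already for the discrete series of $\operatorname{SU}(1,n)$.

The main result of this article is a formula for the gap of every irreducible unitary representation. The associated variety of the annihilator of $V$ is the closure of a nilpotent orbit $\Oc_V\subset\g_\C$. Choose a real point $\ee$ of $\Oc_V$, and let $\hh$ be the dominant conjugate of the neutral element of an $\mathfrak{sl}_2$-triple through $\ee$. Let $\rho$ be the half sum of the positive restricted roots, counted with multiplicities. Then
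\begin{equation}\label{main}
\gap(V,w)=\rho(\hh)+\nu_w(\hh),\qquad \nu_w(H):=\lim_{t\to\infty}\frac{\log w(\exp tH)}{t}\,,
\end{equation}
see Theorem \ref{thm gap}. In particular, the gap does not depend on how fast the matrix coefficients of $\pi$ decay.

The substance of \eqref{main} is the lower bound for non-tempered $\pi$. It requires vectors whose matrix coefficients are as small as in a tempered representation, at all points of $G$ at once. We show that for every unitary representation, every unit vector $v$ microlocalized near $T\ee$, every smooth vector $v_0$ and all $g$ of size polynomial in $T$,
\begin{equation}\label{key}
\int_K|\la v,\pi(kg)v_0\ra|^2\,dk\lesssim T^{-\rho(\hh)+\eps}\,,
\end{equation}
see Theorem \ref{thm key} for the precise statement. For tempered $\pi$ such a bound is suggested by \cite{chh}. In general no decay is available, and \eqref{key} cannot be read off from a single symbol calculus, since the relevant regions of phase space lie below the Planck scale. We use one calculus for each point of $G/K$, and let a convex minimization problem decide in which of them a given frequency is measured. The minimum yields an almost superharmonic function on $G/K$, see Proposition \ref{prop super}.

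Several ideas are borrowed. Microlocalized vectors are used as in \cite{ho,nv}. The minimization is modelled on Kempf's optimal destabilizing subgroup \cite{ke}, and the superharmonic function plays the role of a Margulis function \cite{emm}. The use of convexity is suggested by the $p$-adic idempotents in \cite{ms}.

One motivation for the gap comes from automorphic forms, where it controls the sup-norm. Theorem \ref{thm aut} shows that a nonzero Fourier coefficient attached to $\ee$ makes this control sharp. For instance, in every cuspidal representation of $\SL(n,\R)$ for a congruence subgroup, the critical Sobolev order of the sup-norm is $n(n^2-1)/12$. In \cite{bgkks} this was obtained for tempered minimal principal series.

\section{Some convex analysis on symmetric spaces}

Let $\g=\mathfrak k+\mathfrak p$ be the Cartan decomposition, $\vartheta$ the Cartan involution and $n=\dim G$. We write $\xi(Y)$ for the Killing form of $\xi,Y\in\g$ and put $|\xi|^2=-\xi(\vartheta\xi)$. Let $\af\subset\mathfrak p$ be maximal abelian, with Weyl group $W$ and closed chamber $\af^+$, and define $\kappa(g)\in\af^+$ by $g\in K\exp(\kappa(g))K$. On the Hadamard manifold $Z=G/K$, with base point $o$, we use the two distances
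$$d(go,g'o)=|\kappa(g^{-1}g')|,\qquad D(go,g'o)=2\rho(\kappa(g^{-1}g'))\,.$$
Fix $c_0\geq1$ with $c_0^{-1}d\leq D\leq c_0d$. For $y=go$ set $|\xi|_y=|\Ad(g)^{-1}\xi|$. This norm is self-dual for the Killing form, it is a convex function of $y$, and $|\xi|_x\leq e^{d(x,y)}|\xi|_y$.

Fix irreducible finite dimensional representations $F_1,\dots,F_l$ of $G$ whose highest restricted weights $\lambda_i$ are positive multiples of the fundamental weights. Choose inner products for which $K$ is unitary and $\mathfrak p$ is selfadjoint, so that $\log\|g\|_{F_i}=\lambda_i(\kappa(g))$. Then $D(go,g'o)$ is a positive combination of the functions $\log\|g^{-1}g'\|_{F_i}$. By the three lines theorem, $D$ is convex on $Z\times Z$.

For a nilpotent $\ee\in\g$ let $\hh\in\af^+$ be as in the introduction, and let $\g_j$ be the $j$-eigenspace of $\ad\hh$. Then $m_i:=\lambda_i(\hh)$ is the largest integer with $\ee^{m_i}\neq0$ on $F_i$.

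\begin{lem}\label{lem nil}
Let $\nu$ be a $W$-invariant seminorm on $\af$, for example the one which equals $2\rho$ on $\af^+$.
\begin{enumerate}
\item If $\ee'\in\g$ lies in the closure of the complex orbit of $\ee$, then $\nu(\hh')\leq\nu(\hh)$.
\item If $\|\zeta^{m_i}\|_{F_i}\geq cT^{m_i}$ for all $i$ and $|\zeta|_{go}\leq R$, then
$$\nu(\kappa(g))\geq\tfrac12\nu(\hh)\log(T/R)-C\,,$$
where $C$ depends only on $\ee,\nu$ and $c$.
\end{enumerate}
\end{lem}

\begin{proof}
Given $H\in\af^+$, the dominant conjugate of a supporting functional of $\nu$ at $H$ is a functional $\lambda\leq\nu$ with $\lambda(H)=\nu(H)$. It is a nonnegative combination of the $\lambda_i$. In (1) we have $\lambda_i(\hh')\leq\lambda_i(\hh)$, and we take $H=\hh'$. In (2) we have $cT^{m_i}\leq\|g\|_{F_i}\|g^{-1}\|_{F_i}(CR)^{m_i}$. With $H=\hh$ this gives
$$\nu(\hh)\log(T/R)-C\leq\lambda(\kappa(g))+\lambda(\kappa(g^{-1}))\leq2\nu(\kappa(g))\,.\qedhere$$
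\end{proof}

\begin{lem}\label{lem cartan}
There are $C>0$ and a neighborhood $K_0$ of $\one$ in $K$ such that for all $a,a'\in\exp\af^+$:
\begin{enumerate}
\item $Kao$ contains a $1$-net with at most $Ce^{2\rho(\log a)}$ points.
\item For $k\in K_0$, the point $a'kao$ is within distance $C$ of $Ka'ao$.
\end{enumerate}
\end{lem}

\begin{proof}
The $1$-neighborhood of $Kao$ has volume $O(e^{2\rho(\log a)})$, which gives (1). Choose $K_0$ such that $|\la kf_i,f_i\ra|\geq\frac12$ for unit highest weight vectors $f_i\in F_i$. Then $\|a'ka\|_{F_i}$ lies between $\frac12(a'a)^{\lambda_i}$ and $(a'a)^{\lambda_i}$. Hence $\kappa(a'ka)-\log(a'a)$ is bounded.
\end{proof}

For $u:Z\to\R$ and $\tau>0$ let
$$u_\tau(x):=\inf_{z\in Z}\Big(u(z)+\frac{d(x,z)^2}{2\tau}\Big)$$
be the Moreau envelope. We use two standard properties of Hadamard spaces, see \cite[Ch.~1--2]{ba}. If $f$ is convex and continuous, $t>0$, and $z$ minimizes $\Phi=f+t\,d(x,\cdot)^2$, then
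\begin{equation}\label{strong}\Phi(z')\geq\Phi(z)+t\,d(z,z')^2\,.\end{equation}
Any four points satisfy Reshetnyak's inequality
\begin{equation}\label{quad}d(x,z')^2+d(x',z)^2\leq d(x,z)^2+d(x',z')^2+2d(x,x')d(z,z')\,.\end{equation}

\begin{pro}\label{prop super}
Let $u$ be convex with $|u(x)-u(y)|\leq D(x,y)$. Then
$$\int_Ke^{-u_\tau(gkao)}\,dk\leq e^{d(o,ao)^2/2\tau}\,e^{-u_\tau(go)}\qquad(g,a\in G)\,.$$
\end{pro}

\begin{proof}
After a translation of $u$ we may assume that $g=\one$, and that the infimum defining $u_\tau(o)$ is attained at $z=\exp(\tau\beta)o$ with $\beta\in\af^+$. We identify $\af$ with $\af^*$. Let $x\in Kao$ and $s=d(o,x)$. By \eqref{strong} and \eqref{quad}, every $z'\in Z$ satisfies
\begin{align*}
u(z')+\frac{d(x,z')^2}{2\tau}-u_\tau(o)&\geq\frac{d(z,z')^2-d(o,z')^2+d(x,z')^2}{2\tau}\\
&\geq\frac{d(x,z)^2-d(o,z)^2-s^2}{2\tau}\,.
\end{align*}
Let $\mathbf a:Z\to\af$ be the Iwasawa projection, $x\in N\exp(\mathbf a(x))o$. It is $1$-Lipschitz, so $d(x,z)\geq|\mathbf a(x)-\tau\beta|$. Therefore
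$$u_\tau(x)\geq u_\tau(o)-\beta(\mathbf a(x))-s^2/2\tau\,.$$
It remains to show that $\int_Ke^{\beta(\mathbf a(kao))}\,dk\leq1$. This integral is the spherical function with parameter $\beta-\rho$. It equals $1$ for $\beta\in\rho+W\rho$, see \cite[Ch.~IV]{he}. By H\"older's inequality it suffices to prove that $\beta$ lies in the convex hull of $\rho+W\rho$.

Compare $z$ with $\exp(\tau\beta-tH)o$ for $H\in\af^+$ and let $t\to0^+$. The Lipschitz condition gives $\beta(H)\leq2\rho(H)$. Thus $\beta$ lies in the polytope of all $\beta'=2\rho-\sum t_i\alpha_i$ with $t_i\geq0$ and $\la\beta',\alpha_i\ra\geq0$, where the $\alpha_i$ are the simple roots. (The following description of its vertices is known, cf.\ \cite{ckm}.) If $t_i=0$, then $\la\beta',\alpha_i\ra\geq\la2\rho,\alpha_i\ra>0$. So at a vertex exactly one of the two inequalities is an equality for each $i$. Hence a vertex is the projection of $2\rho$ to $J^\perp$ for a set $J$ of simple roots. This projection is $\rho+w_J\rho$, where $w_J$ is the longest element of the Weyl group of $J$.
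\end{proof}

From now on $T$ is a large parameter. For fixed small $\delta,\theta>0$ we put
$$\ell=\log T,\qquad r=T^\delta,\qquad\tau=\theta\ell\,.$$
Let $D_\tau(\cdot,y)$ be the Moreau envelope of $D(\cdot,y)$. It is convex in $y$, and
\begin{equation}\label{Dtau}D-c_0^2\tau/2\leq D_\tau\leq D,\qquad|D_\tau(x,y)-D_\tau(x',y)|\leq c_0d(x,x')\,.\end{equation}
For the last inequality, replace a competitor $z$ for $x$ by the point of the segment $[x',z]$ at distance $\min(d(x,z),d(x',z))$ from $x'$. For $x\in Z$ and $\xi\in\g$ consider the nonnegative function
\begin{equation}\label{Phi}\Phi_{x,\xi}(y):=D_\tau(x,y)+\frac\theta\ell\,d(o,y)^2+\frac{|\xi|_y}{r^2}\qquad(y\in Z)\,.\end{equation}
We denote its minimum by $U(x,\xi)$ and its unique minimizer by $z(x,\xi)$. Roughly, $U(x,\xi)$ is the $D$-distance from $x$ to the convex set where $|\xi|_y\leq r^2$.

\begin{lem}\label{lem U}
For large $T$ the following holds.
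\begin{enumerate}
\item $\int_Ke^{-U(gkao,\xi)}\,dk\leq e^{d(o,ao)^2/2\tau}e^{-U(go,\xi)}$ for all $g,a\in G$.
\item $|U(x,\xi)-U(x',\xi)|\leq c_0d(x,x')$, and $d(z(x,\xi),z(x',\xi))^2\leq2c_0\theta^{-1}\ell\,d(x,x')$.
\item If $|\xi'-\xi|_{z(x,\xi)}\leq r^{7/4}$, then $d(z(x,\xi),z(x,\xi'))\leq1$ and $|U(x,\xi)-U(x,\xi')|\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $u(x)$ be the minimum of \eqref{Phi} with $D$ in place of $D_\tau$. Then $u$ is convex and $D$-Lipschitz, and $U(\cdot,\xi)=u_\tau$. So (1) is Proposition \ref{prop super}. Part (2) follows from \eqref{Dtau} and \eqref{strong}. In (3), the functions $\Phi_{x,\xi}$ and $\Phi_{x,\xi'}$ differ by at most $3r^{-1/4}$ on the unit ball around $z(x,\xi)$. On the boundary of this ball $\Phi_{x,\xi}\geq U(x,\xi)+\theta/\ell$, by \eqref{strong}. Since $6r^{-1/4}<\theta/\ell$, the convex function $\Phi_{x,\xi'}$ has its minimum inside the ball.
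\end{proof}

\section{Wave packets in unitary representations}

In this section $(\pi,\Hc)$ is any unitary representation of $G$, and $\|\cdot\|_m$ is the standard Sobolev norm of order $m$. A quantity is \emph{negligible}, written $\negl$, if it is $O(T^{-m})$ for every $m$. The constants may depend on fixed parameters such as $\delta$ and $\theta$, but not on $T$, on $\pi$, or on variable points and vectors.

Let $\psi$ be a smooth function supported in the unit ball of $\g$. For $\zeta\in\g$ and $X_0$ in a small fixed neighborhood of $0$ set
$$P(\psi):=\int_\g\psi(r(X-X_0))\,e^{-i\zeta(X)}\pi(\exp X)\,dX\,.$$
The right invariant vector field of $Y\in\g$ is $Y^\sharp(X)=\frac{\ad X}{e^{\ad X}-1}Y$ in exponential coordinates. We define the \emph{center} $\xi$ of $P(\psi)$ by $\xi(Y)=\zeta(Y^\sharp(X_0))$. Thus $|\xi-\zeta|\leq C|X_0||\zeta|$.

Applying $d\pi(Y)$ and integrating by parts replaces the amplitude $\Psi=\psi(r(\cdot-X_0))$ by $i\zeta(Y^\sharp)\Psi-\operatorname{div}(\Psi Y^\sharp)$. On the support of $\Psi$ the field $Y^\sharp$ differs from $Y^\sharp(X_0)$ by $O(|Y|/r)$. Hence
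\begin{equation}\label{packet}\big(d\pi(Y)-i\xi(Y)\big)P(\psi)=|Y|\,(r+|\xi|/r)\,P(\psi')\,,\end{equation}
where $\psi'$ stays in a bounded set of test functions on the unit ball if $\psi$ does, uniformly in $r,X_0,\zeta$ and $Y$. So \eqref{packet} can be iterated.

Fix a real radial $\phi$ with $\int\phi^2=(2\pi)^{-n}$. With $X_0=0$ and $\zeta=\xi$ we define
$$\Pi_{o,\xi}:=r^{n/2}P(\phi),\qquad\Pi_{go,\Ad(g)\xi}:=\pi(g)\Pi_{o,\xi}\pi(g)^{-1}\,.$$
These operators are selfadjoint and uniformly bounded. By Plancherel's theorem on $\g$, for each $y\in Z$ the map
$$\Fc_y:\Hc\to L^2(\g,\Hc),\qquad(\Fc_yv)(\xi)=\Pi_{y,\xi}v,$$
is an isometry. So $\mu_y^v:=\|\Pi_{y,\xi}v\|^2\,d\xi$ is a measure of mass $\|v\|^2$. Plancherel's theorem also gives
\begin{equation}\label{moments}\int|\xi|_{go}^{2m}\,d\mu_{go}^v(\xi)\leq C_m\sum_{j\leq m}r^{2(m-j)}\|\pi(g)^{-1}v\|_j^2\,.\end{equation}
To $(y,\xi)$ we attach the \emph{cell}
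$$\Cc(y,\xi):=\{\zeta\in\g\mid|\zeta-\xi|_y\leq r^{3/2}+r^{-1/2}|\xi|_y\}\,.$$

\begin{lem}\label{lem orth}
If $\Cc(y,\xi)\cap\Cc(y',\xi')=\emptyset$, then $\|\Pi_{y,\xi}\Pi_{y',\xi'}\|$ is negligible, uniformly in $y,y',\xi,\xi'$. For $y'=o$, the operator $\Pi_{o,\xi'}$ may be replaced by any $P(\psi)$ with center $\xi'$ and with $\psi$ in a fixed bounded set.
\end{lem}

\begin{proof}
Suppose that $\|(d\pi(Y)-it)^jx\|\leq C\alpha^j$ and $\|(d\pi(Y)-it')^jx'\|\leq C\alpha'^j$ for $j\leq m$. Write $i(t-t')$ as the difference of these two operators and expand its $m$-th power. Since $d\pi(Y)$ is skew, we get
\begin{equation}\label{sep}|t-t'|^m\,|\la x,x'\ra|\leq C^2(\alpha+\alpha')^m\,.\end{equation}
The cells are compact and convex, so some $Y\in\g$ separates them. This means that $\xi(Y)-\xi'(Y)>r^{1/2}(\alpha+\alpha')$, where $\alpha=|Y|_y(r+|\xi|_y/r)$ and $\alpha'$ is defined likewise. By \eqref{packet} we can apply \eqref{sep} to the images of unit vectors under the two operators, and we obtain the bound $C_mr^{-m/2}$.
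\end{proof}

The next lemma replaces a change of variables between the calculi at two points. It is important that the constant $2$ does not depend on their distance.

\begin{lem}\label{lem transfer}
Fix $A'>0$. Let $\|v\|\leq1$ and $\|v\|_1\leq T^{A'}$, and let $y,y'$ be within distance $A'\ell$ of $o$. Let $S\subset\{|\xi|\leq T^{A'}\}$ and $S'\subset\g$ be Borel sets. Assume that $\xi'\in S'$ whenever $\Cc(y',\xi')$ meets $\Cc(y,\xi)$ for some $\xi\in S$. Then
$$\mu_y^v(S)\leq2\mu_{y'}^v(S')+\negl\,.$$
\end{lem}

\begin{proof}
We have $\Fc_yv=(\Fc_y\Fc_{y'}^*)\Fc_{y'}v$, and $\Fc_y\Fc_{y'}^*$ is a contraction with kernel $\Pi_{y,\xi}\Pi_{y',\xi'}$. Given $m$, split $\Fc_{y'}v$ into three parts. The part on $S'$ has norm $\mu_{y'}^v(S')^{1/2}$. The part on $\{|\xi'|>T^B\}\setminus S'$ has norm at most $T^{-m}$ for large fixed $B$, by \eqref{moments}. The remaining part lives on a set of polynomial volume, and the kernel between this set and $S$ is negligible by Lemma \ref{lem orth}.
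\end{proof}

We record two elementary facts about cells. First, let $|\xi|_y\leq\ell^2r^2$, and let $y'$ and $z$ be within distance $\frac1{20}\log r$ of $y$. Then for large $T$
\begin{equation}\label{cells}\Cc(y,\xi)\cap\Cc(y',\xi')\neq\emptyset\quad\Longrightarrow\quad|\xi'-\xi|_z\leq r^{7/4}\,.\end{equation}
Indeed, $|\xi'-\xi|_y\leq2\ell^2r^{3/2}+r^{31/20}+r^{-2/5}|\xi'|_y$. Hence $|\xi'-\xi|_y\leq C\ell^2r^{8/5}$, and passing to $z$ costs a factor $r^{1/20}$.

Second, fix a nilpotent $\ee\in\g$ and $0<c\leq1$, and put
$$\Omega_T:=\{\xi\in\g\mid|\xi|\leq T^{1+\delta^2},\ \|\xi^{m_i}\|_{F_i}\geq cT^{m_i}\text{ for all }i\}\,.$$
If $\delta\leq\frac12$ and $\delta m_i<\frac12$ for all $i$, then
\begin{equation}\label{stable}\|\zeta^{m_i}-\xi^{m_i}\|_{F_i}=o(T^{m_i})\qquad(|\xi|\leq T^{1+\delta^2},\ \zeta\in\Cc(o,\xi))\,,\end{equation}
since $|\zeta-\xi|\leq2r^{-1/2}T^{1+\delta^2}$.

\begin{thm}\label{thm key}
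Let $\ee\in\g$ be nilpotent, $\nu$ a $W$-invariant seminorm on $\af$, $A\geq1$ and $\eps>0$. Fix $\delta>0$ sufficiently small in terms of these data, and fix $0<c\leq1$ and a compact set $\Kc\subset G$. Then there are $C$ and $m$ with the following property. For every unitary representation $(\pi,\Hc)$, all $v\in\Hc$ and $v_0\in\Hc^\infty$, all $T\geq C$ and all $g\in G$ with $d(o,go)\leq A\log T$,
\begin{multline*}
\int_K\sup_{b\in\Kc}|\la v,\pi(kgb)v_0\ra|^2\,dk\\
\leq C\|v_0\|_m^2\Big(e^{2\nu(\kappa(g))}\,T^{-\rho(\hh)-\nu(\hh)+\eps}\|v\|^2+\mu_o^v(\g\setminus\Omega_T)\Big)\,.
\end{multline*}
\end{thm}

\begin{proof}
We choose $\delta$ such that \eqref{stable} holds and $3\delta(\rho(\hh)+\nu(\hh))<\eps/2$. Below we choose $\theta$ small, and after that an integer $M$ large.

\emph{Reduction.} Let $\|v\|=1$. The vector $\Fc_o^*1_{\Omega_T}\Fc_ov$ differs from $v$ by a vector of norm at most $\mu_o^v(\g\setminus\Omega_T)^{1/2}$. So we may replace $v$ by it, and we write $\mu_y=\mu_y^v$. Now $\|v\|\leq1$, and $\|v\|_1$ is polynomially bounded by \eqref{packet}. By Lemma \ref{lem orth}, the vector $\Pi_{y,\xi}v$ is negligible unless $\Cc(y,\xi)$ meets a cell $\Cc(o,\xi')$ with $\xi'\in\Omega_T$. We apply \eqref{stable} and Lemma \ref{lem nil}(2), with $R=r^3$, to a common point of the two cells. Thus, if $y=g'o$ and $|\xi|_y\leq\ell^2r^2$, then $\Pi_{y,\xi}v$ is negligible unless
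\begin{equation}\label{far}D(o,y)\geq(1-3\delta)\rho(\hh)\ell-C\quad\text{and}\quad2\nu(\kappa(g'))\geq(1-3\delta)\nu(\hh)\ell-C\,.\end{equation}
Let $x=kgo$. Computing the inner product through $\Fc_x$ and using \eqref{moments}, we find for every $m$
$$\sup_{b\in\Kc}|\la v,\pi(kgb)v_0\ra|^2\leq C_m\|v_0\|_m^2\big(\mu_x(|\xi|_x\leq r^2)+r^{-2m}\big)\,.$$
In view of the second condition in \eqref{far}, it suffices to prove
\begin{equation}\label{goal}\int_K\mu_{kgo}(|\xi|_{kgo}\leq r^2)\,dk\leq CT^{-(1-3\delta)\rho(\hh)+\eps/2}\,.\end{equation}

For integers $2\leq b\leq M+2$ we define
\begin{align*}
S_b(x,y)&:=\{\xi\mid d(y,z(x,\xi))\leq b,\ U(x,\xi)\leq b\ell\}\,,\\
I_b(x,x')&:=\int_Z\int_{S_b(x,y)}e^{-U(x',\xi)}\,d\mu_y(\xi)\,dy\,.
\end{align*}
Thus each frequency $\xi$ is measured near its own point $z(x,\xi)$. By \eqref{Phi}, a bound $U(x,\xi)=O(\ell)$ implies $d(o,z(x,\xi))=O(\ell)$ and $|\xi|_{z(x,\xi)}=O(\ell r^2)$. Hence all integrals below extend over sets of polynomial volume, negligible terms remain negligible after integration, and Lemma \ref{lem transfer} applies.

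\emph{Step 1.} We claim that for $d(o,x)\leq A\ell$
\begin{equation}\label{step1}\mu_x(|\xi|_x\leq r^2)\leq CT^{\theta A^2}I_2(x,x)+\negl\,.\end{equation}
If $|\xi|_x\leq r^2$, then $U(x,\xi)\leq\Phi_{x,\xi}(x)\leq\theta A^2\ell+1$. By \eqref{Dtau} this forces $d(x,z(x,\xi))\leq\frac1{30}\log r$ when $\theta$ is small. Unit balls in $Z$ have constant volume, so the left side of \eqref{step1} is a constant multiple of
$$\int_Z\mu_x\big(|\xi|_x\leq r^2,\ d(y,z(x,\xi))\leq1\big)\,dy\,.$$
By \eqref{cells}, Lemma \ref{lem U}(3) and Lemma \ref{lem transfer}, the integrand is at most
$$2\mu_y\big(d(y,z(x,\xi))\leq2,\ U(x,\xi)\leq\theta A^2\ell+2\big)+\negl\,.$$
This proves \eqref{step1}.

\emph{Step 2.} We claim that for $d(x,x')\leq2A\ell/M$
\begin{equation}\label{step2}I_b(x',x')\leq CI_{b+1}(x,x')+\negl\,.\end{equation}
For large $M$, Lemma \ref{lem U}(2) gives
$$d(z(x,\xi),z(x',\xi))\leq\tfrac1{30}\log r,\qquad U(x,\xi)\leq U(x',\xi)+\ell/2\,.$$
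For $y,y'\in Z$ and integers $0\leq t\leq b\ell$ let
$$E_b(y,y',t):=\{\xi\mid d(y,z(x,\xi))\leq b,\ d(y',z(x',\xi))\leq b,\ |U(x',\xi)-t|\leq b\}\,.$$
Then
$$I_b(x',x')\leq C\sum_te^{-t}\iint\mu_{y'}(E_b(y,y',t))\,dy\,dy'\,.$$
If $\xi\in E_b(y,y',t)$, then $|\xi|_{y'}\leq\ell^2r^2$, and the points $y$, $z(x,\xi)$, $z(x',\xi)$ are within $\frac1{20}\log r$ of $y'$. So \eqref{cells}, Lemma \ref{lem U}(3) and Lemma \ref{lem transfer} yield
$$\mu_{y'}(E_b(y,y',t))\leq2\mu_y(E_{b+1}(y,y',t))+\negl\,.$$
Now $E_{b+1}(y,y',t)\subset S_{b+1}(x,y)$. For a given $\xi$, the relevant $y'$ lie in a ball of radius $b+1$, and the relevant $t$ are within $b+1$ of $U(x',\xi)$. Summing over $t$ and integrating over $y'$ gives \eqref{step2}.

\emph{Step 3.} Let $a=\exp(\kappa(g)/M)$, and for $0\leq j\leq M$ set
$$f_j:=\int_KI_{M+2-j}(ka^jo,ka^jo)\,dk\,.$$
Let $j<M$ and $k'\in K_0$. By Lemma \ref{lem cartan}(2) there is $k_1\in K$ such that $k_1a^{j+1}o$ is at bounded distance from $a^jk'ao$. In particular it is within $2A\ell/M$ of $a^jo$. Replace $k$ by $kk_1$ in the integral $f_{j+1}$, and apply \eqref{step2} and Lemma \ref{lem U}(2). This gives
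$$f_{j+1}\leq C\int_KI_{M+2-j}(ka^jo,ka^jk'ao)\,dk+\negl\,.$$
We integrate over $k'\in K_0$ and enlarge $K_0$ to $K$. In $I_b(x,x')$ the point $x'$ enters only through the factor $e^{-U(x',\xi)}$. Hence Lemma \ref{lem U}(1) can be applied for each $\xi$, and we obtain $f_{j+1}\leq CT^{A^2/2\theta M^2}f_j+\negl$. After $M$ steps,
\begin{equation}\label{step3}\int_KI_2(kgo,kgo)\,dk=f_M\leq CT^{A^2/2\theta M}I_{M+2}(o,o)+\negl\,.\end{equation}

\emph{Step 4.} Let $b=M+2$ and $S_y=S_b(o,y)$. We first show that
\begin{equation}\label{bessel}\int_Z\mu_y(S_y)\,dy\leq C\,.\end{equation}
Suppose that $\xi\in S_y$, $\xi'\in S_{y'}$ and $\zeta\in\Cc(y,\xi)\cap\Cc(y',\xi')$. By \eqref{cells} and Lemma \ref{lem U}(3), both $y$ and $y'$ are within $b+1$ of $z(o,\zeta)$. Therefore, by Lemma \ref{lem orth}, the contraction $1_{S_y}\Fc_y\Fc_{y'}^*1_{S_{y'}}$ is negligible when $d(y,y')>2b+2$. By Schur's test, the map $x\mapsto(1_{S_y}\Fc_yx)_{y\in Z}$ from $\Hc$ to $L^2(Z\times\g,\Hc)$ is uniformly bounded. This is \eqref{bessel}.

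For $\xi\in S_y$ we have $U(o,\xi)\geq D(o,y)-c_0b-c_0^2\tau/2$. So \eqref{far} and \eqref{bessel} give
$$I_{M+2}(o,o)\leq CT^{-(1-3\delta)\rho(\hh)+c_0^2\theta/2}\,.$$
Together with \eqref{step1} and \eqref{step3} this proves \eqref{goal}, provided that
$$\theta A^2+c_0^2\theta/2+A^2/(2\theta M)\leq\eps/2\,.$$
This holds for small $\theta$ and large $M$.
\end{proof}

\section{Sobolev norms for unitary representations}

\subsection{The Sobolev gap}
Now $\pi$ is irreducible, and $V^\infty=\Hc^\infty$. Let $V_T$ be the sum of the $K$-isotypic components of $V$ on which $1+\Delta_K\leq T^2$. We use the following known results.

\begin{enumerate}
\item[(a)] The smooth vectors of the completion of any $G$-continuous norm $p$ form the Fr\'echet space $V^\infty$ \cite{c,w,bk}. In particular, $q$ is dominated by a standard Sobolev norm of $p$. The norms $\|\cdot\|_m$ and $q_m$ are equivalent, since the Casimir element acts by a scalar \cite{ne}.
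\item[(b)] The zero set of $\operatorname{gr}\operatorname{Ann}V$ is the closure of a nilpotent orbit $\Oc_V\subset\g_\C$ \cite{j}, and $\dim\Oc_V=2\operatorname{GKdim}V$ \cite{v}. The wave front set of $\pi$ is the closure of the union of the wave front sets at $\one$ of the functions $\operatorname{tr}(\pi(g)S)$, with $S$ of trace class. Viewed in $\g$, it meets $\Oc_V$ \cite{ho,bv,ro}.
\item[(c)] Let $G_1$ be the product of the simple factors of $G$ which act nontrivially. For $v_0\in V$ there are $c_1,k,C>0$ with $|\la u,\pi(g)v_0\ra|\leq Ce^{-c_1d(o,go)}q_k(u)$ for all $g\in G_1$ and $u\in V$. See \cite[Ch.~IV, \S5]{bw} and \cite{chh}.
\item[(d)] For $\chi\in C_c^\infty(0,\infty)$, the operators $\chi(T^{-2}(1+\Delta_K))$, $T\geq1$, are convolutions with a bounded family in $L^1(K)$, cf.\ \cite[\S2]{bgt}.
\end{enumerate}

By (d) and a dyadic decomposition, $G$-continuous norms $p,p'$ satisfy, for $s\geq0$ and $\eps>0$,
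\begin{gather}
p_s\leq CT^{s+\eps}p\ \text{ on }V_T\,,\label{LP1}\\
p'\leq CT^sp\ \text{ on }V_T\text{ for all }T\geq1\quad\Longrightarrow\quad p'\lesssim p_{s+\eps}\,.\label{LP2}
\end{gather}
A continuous norm on $V^\infty$ for which $g$ has operator norm $O(w(g))$ belongs to $\Norm(V,w)$, since the $K$-types have finite multiplicity.

A weight satisfies $w\geq1$. By subadditivity, the limit $\nu_w$ in \eqref{main} exists, it is a $W$-invariant seminorm on $\af$, and $w(g)\gtrsim e^{\nu_w(\kappa(g))}$. Fix $\ee\in\g\cap\Oc_V$ in the wave front set, and put
$$\gamma:=\rho(\hh)+\nu_w(\hh)\,.$$
By Lemma \ref{lem nil}(1), this number depends only on $\Oc_V$ and $w$.

\begin{thm}\label{thm gap}
Let $\pi$ be an irreducible unitary representation of $G$ and $w$ a weight.
\begin{enumerate}
\item For all $p\in\Norm(V,w)$ and $s>\gamma/2$ one has $p\lesssim q_s$ and $q\lesssim p_s$.
\item There are $p,p^*\in\Norm(V,w)$ such that $q\lesssim p_s$ and $p^*\lesssim q_s$ both fail for $0\leq s<\gamma/2$, and $p^*\lesssim p_s$ fails for $0\leq s<\gamma$.
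\end{enumerate}
In particular, $\gap(V,w)=\rho(\hh)+\nu_w(\hh)$.
\end{thm}

The last assertion follows at once from (1) and (2), which we prove in the next two subsections.

\subsection{The upper bound}
Let $\mathcal N=\g\cap\overline{\Oc_V}$.

\begin{lem}\label{lem ann}
Fix $\eta>0$. Then $\|\Pi_{o,\xi}\|$ is negligible for $|\xi|\geq r^2$ and $\operatorname{dist}(\xi,\mathcal N)\geq\eta|\xi|$.
\end{lem}

\begin{proof}
By compactness, one of finitely many elements $u\in\operatorname{Ann}V$, of degree $k$ say, has a symbol with $|\sigma(\xi)|\gtrsim|\xi|^k$. By \eqref{packet},
$$0=d\pi(u)P(\psi)=i^k\sigma(\xi)P(\psi)+r^{-1}|\xi|^kP(\psi')$$
with $\psi'$ bounded. Each application of this identity gains a factor $r^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}(1)]
Let $\eps>0$ and let $L$ be a large constant. By the Jacobson--Morozov theorem and the Iwasawa decomposition, every $\zeta\in\mathcal N$ lies in $\Ad(k)\bigoplus_{j\geq2}\g_j(\hh')$, with $k\in K$ and with $\hh'$ one of finitely many elements of $\af^+$. Here $\g_j(\hh')$ denotes the eigenspaces of $\ad\hh'$. With $a=\exp(\frac12\log L\cdot\hh')$ we have $|\zeta|_{kao}\leq|\zeta|/L$.

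By Lemmas \ref{lem nil}(1) and \ref{lem cartan}(1), we can therefore choose $g_1,\dots,g_J\in G$ and $\eta>0$ with
$$J\leq CL^{\rho(\hh)},\qquad w(g_i)\leq CL^{\nu_w(\hh)/2+\eps}\,,$$
where $C$ is independent of $L$, and with the following property. If $\operatorname{dist}(\xi,\mathcal N)\leq\eta|\xi|$, then $|\xi|_{g_io}\leq3|\xi|/L$ for some $i$.

Let $v\in V_T$ be a unit vector. By \eqref{moments}, $\mu_o^v(|\xi|\leq R_0)\geq\frac12$ for $R_0=C'T$. Put $R_j=R_0(4/L)^j$, and let $j_0$ be the last index with $R_{j_0}\geq r^2$. Let $t_j$ be the maximum of $\mu_{go}^v(|\xi|_{go}\leq R_j)$ over all products $g$ of at most $j$ of the $g_i$. These $g$ satisfy $d(o,go)=O(\ell)$.

Let $j<j_0$. By Lemma \ref{lem ann}, up to a negligible error $\mu^v_{go}$ gives no mass to the part of $\{|\xi|_{go}\leq R_j\}$ outside the sets
$$\{|\xi|_{go}\leq R_{j+1}\}\qquad\text{and}\qquad\{|\xi|_{go}\leq R_j,\ |\xi|_{gg_io}\leq3R_j/L\}\quad(1\leq i\leq J)\,.$$
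If $\xi$ lies in the $i$-th of the latter sets and $\Cc(gg_io,\xi')$ meets $\Cc(go,\xi)$, then $|\xi'-\xi|_{gg_io}\leq C_Lr^{-1/2}R_j$. So $|\xi'|_{gg_io}\leq R_{j+1}$ for large $T$, and Lemma \ref{lem transfer} gives
$$t_j\leq(2J+1)\,t_{j+1}+\negl\,.$$

Let $p\in\Norm(V,w)$. By (a) and \eqref{packet} there is $k=k(p)$ with $\|\Pi_{o,\xi}u\|\lesssim r^kp(u)$ for $|\xi|\leq Lr^2$ and $u\in V^\infty$. We apply this to $u=\pi(g)^{-1}v$, where $p(u)\lesssim w(g)p(v)$. Altogether
$$\tfrac12\leq t_0\lesssim\big(CL^{\gamma+2\eps}\big)^{j_0}\big(r^{2n+2k}p(v)^2+\negl\big)\,,$$
again with $C$ independent of $L$. Since $j_0\leq\log R_0/\log(L/4)$, the first factor is $O(T^{\gamma+3\eps})$ for large $L$. For small $\delta$ we conclude that $q\lesssim T^{\gamma/2+2\eps}p$ on $V_T$. By \eqref{LP2}, $q\lesssim p_s$ for all $s>\gamma/2$.

For the other inequality we may assume that $p$ is $K$-invariant. Set
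$$p^*(u):=\sup\{|\la u,v\ra|\mid v\in V^\infty,\ p(v)\leq1\}\,.$$
From $q_{-s}\lesssim p$ we get $p^*\lesssim q_s$. Hence $p^*$ is a continuous norm on $V^\infty$, and $p^*\in\Norm(V,w)$ because $w$ is symmetric. What we have proved, applied to $p^*$, gives $q_{-s}\lesssim p^*$. Finally, for $v\in V$ we have
$$p(v)=\sup\{|\la v,u\ra|\mid u\in V,\ p^*(u)\leq1\}\,,$$
by the Hahn--Banach theorem and smoothing with a $K$-finite approximate identity on $K$. Hence $p\lesssim q_s$.
\end{proof}

\subsection{The lower bound}
We may assume that $\ee\neq0$.

\begin{lem}\label{lem WF}
There are $c>0$ and a sequence $T\to\infty$ with the following property. For all small $\delta,\eps>0$ there are unit vectors $v\in V_{T^{1+\eps}}$ such that $\mu_o^v(\g\setminus\Omega_T)$ is negligible.
\end{lem}

\begin{proof}
Choose $c$ and a ball $B$ around $\ee/|\ee|$ such that $\|\xi^{m_i}\|_{F_i}\geq c$ on $B$ for all $i$. By (b) there are a test function $\Psi$ on $\g$ with arbitrarily small support around $0$, a constant $C_0$, and a sequence $\zeta\to\infty$ with $\zeta/|\zeta|$ arbitrarily close to $\ee/|\ee|$, such that
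$$\Big\|\int\Psi(X)e^{-i\zeta(X)}\pi(\exp X)\,dX\Big\|\geq T^{-C_0},\qquad T:=|\zeta|\,.$$
A partition of unity writes this operator as a sum of $O(r^n)$ operators $P(\psi)$ with bounded $\psi$. Their centers, divided by $T$, lie in a fixed compact subset of the interior of $B$. One of these operators has norm at least $T^{-C_1}$. Let $\xi_0$ be its center, and choose a unit vector $v'=P(\psi)u$ with $\|u\|\leq2T^{C_1}$.

By Lemma \ref{lem orth}, $\Pi_{o,\xi}v'$ is negligible unless $\Cc(o,\xi)$ meets $\Cc(o,\xi_0)$, and in that case $\xi\in TB\subset\Omega_T$. By \eqref{packet}, $\|v'\|_m\leq C_mT^{C_1+m}$ for all $m$. So the region $|\xi|>T^{1+\delta^2}$ has negligible mass by \eqref{moments}. For the same reason $v'$ differs negligibly from its normalized projection $v$ to $V_{T^{1+\eps}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm gap}(2)]
Fix $0\neq v_0\in V$ and consider the norm
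$$p(u):=\sup_{g\in G}\frac{|\la u,\pi(g)v_0\ra|}{w(g)}\,.$$
It lies in $\Norm(V,w)$, and so does its dual $p^*$, defined as above. Write $\nu=\nu_w$. Averaging over the Weyl group of the factors outside $G_1$ shows that projection to the $G_1$-component does not increase $\nu$. Hence
\begin{equation}\label{pG1}p(u)\lesssim\sup_{g\in G_1}e^{-\nu(\kappa(g))}|\la u,\pi(g)v_0\ra|\,.\end{equation}
By (c) we can fix $A$ such that, for $u\in V_{T^2}$, the elements with $d(o,go)>A\ell$ contribute $O(T^{-\gamma}\|u\|)$ to \eqref{pG1}. The other $g\in G_1$ admit a $T^{-\gamma}$-net $\Sigma$, for a left invariant metric, with polynomially many points. Since $v_0$ is smooth,
$$p(u)\lesssim\max_{g\in\Sigma}e^{-\nu(\kappa(g))}|\la u,\pi(g)v_0\ra|+T^{-\gamma}\|u\|\qquad(u\in V_{T^2})\,.$$

Let $\eps>0$ be small, choose $\delta$ according to Theorem \ref{thm key}, and take $v$ from Lemma \ref{lem WF}. Let $u$ be the centered complex Gaussian vector in the finite dimensional space $V_{T^{1+\eps}}$ with
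$$\mathbb E|\la u,x\ra|^2=\int_K|\la\pi(k)v,x\ra|^2\,dk\qquad(x\in\Hc)\,.$$
Then $\mathbb E\|u\|^2=1$ and $\mathbb E\|u\|^4\leq2$. By the inequalities of Paley--Zygmund and Markov, $\frac12\leq\|u\|^2\leq100$ with probability at least $\frac18-\frac1{100}$.

By Theorem \ref{thm key}, for $g\in\Sigma$ the Gaussian variable $e^{-\nu(\kappa(g))}\la u,\pi(g)v_0\ra$ has variance $O(T^{-\gamma+\eps})$. So the probability that one of these variables exceeds $T^{-\gamma/2+\eps}$ in modulus is at most $|\Sigma|\exp(-c'T^\eps)$, which tends to $0$. Hence for all large $T$ in our sequence there is $u\in V_{T^{1+\eps}}$ with
$$\|u\|\asymp1,\qquad p(u)\lesssim T^{-\gamma/2+\eps},\qquad p^*(u)\geq\frac{\|u\|^2}{p(u)}\gtrsim T^{\gamma/2-\eps}\,.$$
As $\eps$ is arbitrary, the three assertions follow from \eqref{LP1}.
\end{proof}

\subsection{Isometric norms}
For $w=\one$ the theorem gives $\gap(V)=\rho(\hh)=\frac12\sum_{j>0}j\dim\g_j$. Since $\frac12\dim\Oc_V=\frac12\dim\g_1+\sum_{j\geq2}\dim\g_j$, we obtain:

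\begin{cor}\label{cor GK}
For every irreducible unitary representation,
$$\gap(V)=\operatorname{GKdim}V+\sum_{j\geq3}\big(\tfrac j2-1\big)\dim\g_j\,.$$
In particular, $\gap(V)=\operatorname{GKdim}V$ if and only if $(\ad\ee)^3=0$.
\end{cor}

\begin{rem}\label{rem max}
The simple restricted roots take the values $0,1,2$ on $\hh$. Hence $\gap(V)\leq\sum_{\alpha>0}\dim\g^\alpha\cdot\operatorname{ht}(\alpha)$. This is the value found in \cite{bgkks} for the tempered minimal principal series, so it is the maximum of the gap on the unitary dual. The Speh representations of $\SL(2m,\R)$ have Jordan type $(2^m)$ and gap $m^2$. The intermediate discrete series of $\operatorname{SU}(1,n)$, for which \cite{bgkks} gives the lower bound $2n-1$, have Jordan type $(3,1^{n-2})$ and gap $2n$. We make no claim about the endpoint $s=\gamma/2$, or about modules which are not unitarizable.
\end{rem}

The theorem also has a formulation as a factorization result.

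\begin{cor}
Let $0\neq v_0\in V$. If $s>\rho(\hh)/2$, then every $v\in\Hc$ with $q_s(v)<\infty$ factorizes as $v=\pi(f)v_0$ with $f\in L^1(G)$. For $0\leq s<\rho(\hh)/2$ this is false.
\end{cor}

\begin{proof}
With the quotient norm, $\pi(L^1(G))v_0\subset\Hc$ is an isometric Banach representation. Its $K$-finite vectors form a nonzero submodule of $V$, hence all of $V$. Its norm therefore lies in $\Norm(V,\one)$, and by the triangle inequality it dominates all norms in this set. Now apply Theorem \ref{thm gap}, and for the second assertion the closed graph theorem.
\end{proof}

\subsection{Automorphic norms}
Let $\Gamma<G$ be a lattice and $\eta\neq0$ a continuous $\Gamma$-invariant functional on $V^\infty$. Assume that the functions $\varphi_v(g)=\eta(\pi(g)v)$ are bounded, as is the case for cusp forms. Then $p_{\rm aut}(v):=\sup|\varphi_v|$ lies in $\Norm(V,\one)$. Following \cite{bgkks} we set
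$$s_{\rm aut}:=\inf\{s\geq0\mid p_{\rm aut}\lesssim q_s\}\,.$$

In this subsection $(\ee,\hh,\mathsf f)$ is any $\mathfrak{sl}_2$-triple in $\g$. After conjugating all data we may assume that $\hh\in\af^+$. Let $N_k=\exp\mathfrak n_k$ with $\mathfrak n_k=\bigoplus_{j\leq-k}\g_j$. The character $\chi(\exp X)=e^{i\ee(X)}$ of $N_2$ is invariant under conjugation by $N_1$. We say that $\eta$ has a \emph{nonzero Fourier coefficient at $\ee$} if $\Gamma$ meets $N_1$ and $N_2$ in cocompact subgroups, $\chi$ is trivial on $\Gamma\cap N_2$, and the functional
$$\lambda(v):=\int_{(\Gamma\cap N_2)\backslash N_2}\chi(u)^{-1}\varphi_v(u)\,du$$
does not vanish on $V^\infty$.

\begin{thm}\label{thm aut}
If $\eta$ has a nonzero Fourier coefficient at $\ee$, then
$$\tfrac12\rho(\hh)\leq s_{\rm aut}\leq\tfrac12\gap(V)\,.$$
Both inequalities are equalities if $\ee\in\Oc_V$, or if all simple restricted roots take the value $2$ on $\hh$.
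\end{thm}

\begin{proof}
The second inequality and the last assertion follow from Theorem \ref{thm gap} and Remark \ref{rem max}. Suppose that $p_{\rm aut}\lesssim q_s$. Let $\eps>0$, put $a=\exp(\frac12\ell\hh)$, and choose a small $\delta<\eps$ according to Theorem \ref{thm key}, with $\nu=0$ and $A=1+|\hh|$. The functional $\lambda_T:=\lambda\circ\pi(a)^{-1}$ satisfies $|\lambda_T|\lesssim q_s$ uniformly in $T$. It transforms under $N_2$ by the character $\chi_T(\exp X)=e^{iT\ee(X)}$.

Choose $v_0$ with $\lambda(v_0)\neq0$ and a compact neighborhood $B$ of $\one$ in $N_1$. The function $x\mapsto\lambda(\pi(x)v_0)$ on $N_1$ is left invariant under $\Gamma\cap N_1$. Conjugation by $a^{-1}$ dilates $N_1$, so a fixed proportion of $a^{-1}Ba$ is filled by translates of a compact fundamental domain. Hence
\begin{equation}\label{aut1}\int_B|\lambda_T(\pi(xa)v_0)|^2\,dx\gtrsim1\,.\end{equation}

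Fix $\psi\in C_c^\infty(N_2)$ with integral $1$, and let $Q=\int_{N_2}\psi(u)\chi_T(u)^{-1}\pi(u)\,du$. Then $\lambda_T\circ Q=\lambda_T$. We claim that
\begin{equation}\label{aut2}\|Q\pi(xa)v_0\|_m\leq C_mT^m\qquad(x\in B)\,.\end{equation}
To see this, move $d\pi(Y)$ past $\pi(ux)$ and expand $\Ad(ux)^{-1}Y$ in a basis of eigenvectors of $\ad\hh$. A basis vector in $\g_j$ with $j\geq-1$ can be moved past $\pi(a)$ at the cost of $O(T^{1/2})$. A basis vector in $\mathfrak n_2$ is removed by an integration by parts in $u$, at the cost of $O(T)$. The resulting integrals have the same form as before, and \eqref{aut2} follows by induction.

Let $T'=T^{1+\delta^2/2}$, let $v'\in V_{T'}$ represent the restriction of $\lambda_T$ to $V_{T'}$, and put $v=Q^*v'$. Then $\|v\|_m\leq C_mT'^{\,s+m}$, and \eqref{aut2} gives
\begin{equation}\label{aut3}\lambda_T(\pi(xa)v_0)=\la\pi(xa)v_0,v\ra+\negl\qquad(x\in B)\,.\end{equation}
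By \eqref{moments}, the region $|\xi|>T^{1+\delta^2}$ has negligible mass for $\mu_o^v$. For $Y\in\mathfrak n_2$, integration by parts gives
$$\|(d\pi(Y)-iT\ee(Y))^mv\|\leq C_m|Y|^mT'^{\,s}\,.$$
By \eqref{sep}, $\Pi_{o,\xi}v$ is therefore negligible unless $\Cc(o,\xi)$ meets $T\ee+\mathfrak n_2^\perp=T\ee+\bigoplus_{j\leq1}\g_j$. For $\zeta$ in this affine space, the block of $\zeta^{m_i}$ from the lowest to the highest $\hh$-eigenspace of $F_i$ is that of $T^{m_i}\ee^{m_i}$, which is nonzero. By \eqref{stable}, $\mu_o^v(\g\setminus\Omega_T)$ is negligible for a suitable $c$.

Let $P$ be the parabolic subgroup with Lie algebra $\bigoplus_{j\geq0}\g_j$. The map $N_1\to G/P=K/(K\cap P)$ is an open embedding, and conjugation by $a^{-1}$ keeps compact subsets of $P$ bounded. So for a suitable compact set $\Kc$, \eqref{aut1}, \eqref{aut3} and Theorem \ref{thm key} give
$$1\lesssim\int_K\sup_{b\in\Kc}|\la v,\pi(kab)v_0\ra|^2\,dk\lesssim T^{-\rho(\hh)+\eps}\,T'^{\,2s}\,.$$
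Letting $T\to\infty$ and then $\eps\to0$, we get $s\geq\rho(\hh)/2$.
\end{proof}

A nonzero cusp form for a congruence subgroup of $\SL(n,\mathbb Z)$ has a nonzero Whittaker coefficient at some cusp \cite{sh}. This is a Fourier coefficient at a principal nilpotent element, for which $\rho(\hh)=n(n^2-1)/6$.

\begin{cor}
Every nonzero cuspidal realization of an irreducible unitary representation of $\SL(n,\R)$, for a congruence subgroup of $\SL(n,\mathbb Z)$, has
$$s_{\rm aut}=\frac{n(n^2-1)}{12}\,.$$
\end{cor}

\end{document}
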